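\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\begin{document}

\title[Torus actions with the minimal number of fixed points]{On torus actions with the minimal number of fixed points on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
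In connection with a problem of Tolman, we consider smooth complex projective varieties of dimension $n$ on which a torus acts with $n+1$ fixed points, the least possible number. We classify them, for every $n$, when the action is faithful and the torus has dimension at least two. Besides projective spaces and odd-dimensional quadrics there are exactly two: the adjoint variety of $G_2$ and the smooth hyperplane section of $LG(3,6)$. No assumption is made on the weights or on the Fano index. This solves the K\"ahler case of the classification problem for Hamiltonian actions with $n+1$ fixed points, for every torus other than the circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hamiltonian torus action on a closed symplectic manifold of dimension $2n$ has at least $n+1$ fixed points, and if there are exactly $n+1$, then the manifold has the Betti numbers of $\PP^n$. In analogy with Petrie's conjecture \cite{Pe}, Tolman \cite{T} raised the problem of describing the Hamiltonian manifolds with these Betti numbers. She asked in particular whether their cohomology ring determines their total Chern class.

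For circle actions with $n+1$ fixed points, the answer is known only for $n\leq 4$. The case $n=3$ is due to Tolman \cite{T} and McDuff \cite{Mc}, and the case $n=4$ to Godinho--Sabatini \cite{GS} and Jang--Tolman \cite{JT}. For larger $n$, the known results identify a given model under an additional hypothesis. Hattori \cite{Ha} and Li \cite{Li1} recognize projective spaces and quadrics from the first Chern class or the largest weight. For $n=5$, Li \cite{Li2,Li3} recognizes the invariants of a coadjoint orbit of $G_2$ from the largest weight, or from the first Chern class and the volume. Actions with pairwise independent weights (GKM actions) were studied by Morton \cite{Mo}.

The problem is also open for K\"ahler manifolds, where it becomes part of the classification of Fano manifolds with the Betti numbers of $\PP^n$. We refer to \cite{GKMS} for the history of that question, and for the classification of Fano $n$-folds with a full exceptional collection of length $n+1$ when $n\leq 4$.

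In this paper we treat the K\"ahler case in all dimensions, for \textbf{tori of dimension at least two}. The examples are $\PP^n$, the quadric $Q^n$ with $n$ odd, the smooth hyperplane section $X_{16}$ of the Lagrangian Grassmannian $LG(3,6)$, and the adjoint variety $X_{18}$ of $G_2$ (see Section~\ref{sec:examples}). Let $L$ be the ample generator of the Picard group, let $k_0$ be the \textbf{index}, so that $c_1=k_0L$, and let $x_j$ be the positive generator of $H^{2j}(X;\Z)$. The cohomology ring is described by the integers $a_j$ with $Lx_{j-1}=a_jx_j$. These invariants are listed in Table~\ref{table:intro}.

\begin{table}[h]
\centering
\begin{tabular}{|c||c|c|c|c|}
\hline
$X$ & $\dim X$ & $k_0$ & $L^n$ & $(a_1,\ldots,a_n)$\\ \hline\hline
$\PP^n$ & $n$ & $n+1$ & $1$ & $(1,\ldots,1)$\\ \hline
$Q^n$ & $n$ odd & $n$ & $2$ & $(1,\ldots,1,2,1,\ldots,1)$\\ \hline
$X_{16}$ & $5$ & $3$ & $16$ & $(1,2,4,2,1)$\\ \hline
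$X_{18}$ & $5$ & $3$ & $18$ & $(1,3,2,3,1)$\\ \hline
\end{tabular}
\medskip
\caption{Invariants of the examples.}\label{table:intro}
\end{table}

\subsection{Main results}
We prove that there are no other examples.

\begin{maintheorem}
Let $X$ be a smooth complex projective variety of dimension $n$. Suppose that an algebraic torus of dimension at least two acts faithfully on $X$ with exactly $n+1$ fixed points. Then $X$ is isomorphic to
\begin{itemize}
\item the projective space $\PP^n$; or
\item the quadric $Q^n$, with $n$ odd; or
\item one of the fivefolds $X_{16}$ and $X_{18}$.
\end{itemize}
\end{maintheorem}

Any number of weights at a fixed point may be proportional. The assumption on the dimension of the torus cannot be dropped, since the Fano threefolds $V_5$ and $V_{22}$ of \cite{Mc} carry $\C^*$-actions with four fixed points.

\begin{cor}\label{cor:kahler}
Let $X$ be a closed connected K\"ahler manifold of real dimension $2n$ with an effective, holomorphic, Hamiltonian action of a compact torus of dimension at least two, having $n+1$ fixed points. Then $X$ is biholomorphic to a variety in Table~\ref{table:intro}. In particular, among such manifolds the integral cohomology ring determines the biholomorphism type and the total Chern class, and $X\cong\PP^n$ if $n$ is even.
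\end{cor}

The submanifolds fixed by a circle in the torus again have the minimal number of fixed points, but no classification of them is available. We therefore work with invariant divisors instead. From the equivariant Hilbert series we construct a plane convex set $K$. If $K$ lies in a line, then $X$ is $\PP^n$ or $Q^n$ (Proposition~\ref{prop:flat}). Otherwise, each fixed point outside $K$ gives a divisor in $|L|$ (Proposition~\ref{prop:linear}). By bounding the dimension of its singular locus from both sides, we show that these points form closed polygons circumscribed about $K$ (Propositions~\ref{prop:two} and \ref{prop:cyclic}). They then satisfy a linear recurrence with integer coefficients, which forces them to be the vertices of an affinely regular hexagon (Proposition~\ref{prop:hexagon}).

The argument uses the complex structure and both dimensions of the torus. It does not cover non-K\"ahler symplectic manifolds, and it leaves the following question open.

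\begin{question}
Let $X$ be a smooth projective variety of dimension $n\geq 6$ with a $\C^*$-action having $n+1$ fixed points. Is $X$ a projective space or a quadric?
\end{question}

\section{Preliminaries}

Until Section~\ref{sec:examples}, the torus $T=(\C^*)^2$, with character lattice $M$, acts faithfully with $n+1$ fixed points on a smooth projective variety $X$ of dimension $n$. We set $\dim\varnothing=-1$ and $\codim\varnothing=n+1$.

\subsection{Fixed points and weights}
By the Bia{\l}ynicki-Birula decomposition \cite{BB}, $X$ is a union of $n+1$ affine cells. As $b_{2j}(X)\geq1$, there is one in each dimension. So $H^{2j}(X;\Z)\cong\Z$ for $0\leq j\leq n$, and $\Pic X=\Z L$ with $L$ ample. Being rational, $X$ is Fano. By Kodaira vanishing, $H^i(X,L^e)=0$ for $0<i<n$ and all $e$, and also for $i=n$ and $e\geq 0$. Hence the ring $S=\bigoplus_{e\geq0}H^0(X,L^e)$ is Cohen--Macaulay.

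Fix a linearization of $L$. The \textbf{weights} at a fixed point $p$ are those of the cotangent space at $p$, and $h(p)\in M$ is the weight of the fibre of $L$ at $p$. A section of $L^e$ of weight $\beta$, with $e\geq1$, has \textbf{slope} $\beta/e$. It vanishes at $p$ unless its slope is $h(p)$. For a fixed large $e$, we choose weight vectors $\sigma_p\in H^0(X,L^e)$ such that $\sigma_p$ vanishes at all fixed points except $p$.

A rational linear form $\eta\neq0$ on $M_\R$ determines a one-dimensional subtorus of $T$. For a level line $\Lambda$ of $\eta$, let $X_\Lambda$ be the union of the fixed components of this subtorus that contain a point $p\in X^T$ with $h(p)\in\Lambda$.

\begin{lemma}\label{lem:dim}
Every closed invariant subset $Y$ satisfies $\dim Y+1\leq|Y^T|$. If equality holds, then it also holds for each $Y\cap X_\Lambda$. Moreover, $h$ is injective and its image is not contained in a line.
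\end{lemma}

\begin{proof}
By Borel's fixed point theorem, the $\sigma_p$ with $p\in Y^T$ have no common zero on $Y$. Since $L$ is ample, this gives the inequality.

The sections of $L^e$ with slope in $\Lambda$ span a linear system with no base point on $X_\Lambda$. So $\dim(Y\cap X_\Lambda)+1$ general members have no common zero on $Y\cap X_\Lambda$. Taken together, over all level lines of $\eta$, they have no common zero on $Y$, by Borel's theorem for the subtorus. Therefore
$$\dim Y+1\leq\sum_\Lambda\big(\dim(Y\cap X_\Lambda)+1\big)\leq|Y^T|,$$
which gives the second claim. If $h(p)=h(q)$ with $p\neq q$, then $\sigma_p+\sigma_q$ and the remaining $\sigma_r$ would be $n$ sections with no common zero on $X$. If the image of $h$ were contained in a line $\Lambda$, then $X_\Lambda=X$, and the action would not be faithful.
\end{proof}

From now on we identify $p$ with $h(p)$, and regard $X^T$ as a subset of the plane $M_\R$. By Lemma~\ref{lem:dim}, if $\Lambda$ contains $\mu\geq1$ fixed points, then $X_\Lambda$ is connected of dimension $\mu-1$.

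\subsection{Cells and structure constants}
Call a linear form $\xi$ on $M_\R$ \textbf{generic} if it is injective on $M$. We think of $\xi$ as a height, and number the fixed points so that
$$\xi(p_0)>\xi(p_1)>\cdots>\xi(p_n).$$
Let $C_j$ and $C_j^+$ be the Bia{\l}ynicki-Birula cells at $p_j$ whose coordinates have the weights with $\xi(w)<0$ and $\xi(w)>0$, respectively. On $C_j$ the bundle $L$ has a generator of weight $p_j$. So a weight vector of $H^0(X,L^e)$ that is nonzero on $C_j$ has slope of height at most $\xi(p_j)$. In case of equality, it is a constant multiple of the $e$-th power of this generator.

It follows that $Z_j:=C_j\cup\cdots\cup C_n$ is the zero set of $\sigma_{p_0},\ldots,\sigma_{p_{j-1}}$, and that $C_j$ is open in it. All components of $Z_j$ have dimension at least $n-j$, and there is only one cell in each dimension. Hence $\dim C_j=n-j$ and $Z_j=\overline{C_j}$. Note that $Z_j$ depends only on the set of the $j$ highest points, so we also write it as $Z(p_0,\ldots,p_{j-1})$. In the same way $Y_j:=\overline{C_j^+}$ has dimension $j$ and fixed points $p_0,\ldots,p_j$. It meets $Z_j$ only at $p_j$, transversally.

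The class $[Z_j]$ is the positive generator of $H^{2j}(X;\Z)$. So the positive integers $a_j$ defined by $L\cdot[Z_{j-1}]=a_j[Z_j]$ do not depend on $\xi$. We have $a_1=1$ and $L^j\cdot Y_j=a_1\cdots a_j$. On $Y_j$, the sections $\sigma_{p_0},\ldots,\sigma_{p_{j-1}}$ vanish simultaneously only at $p_j$, so the weighted B\'ezout theorem on $C_j^+$ gives
\begin{equation}\label{eq:bezout}
a_1\cdots a_j=\frac{\prod_{i<j}\xi(p_i-p_j)}{\prod_{\xi(w)>0}\xi(w)},
\end{equation}
where $w$ runs over the weights at $p_j$. For Hamiltonian circle actions, the corresponding facts are due to Tolman \cite{T}.

\begin{lemma}\label{lem:line}
Let $\Lambda$ be a level line of a rational form $\eta$, with exactly $u$ fixed points strictly above it.
\begin{enumerate}
\item Every fixed point $q\in\Lambda$ has exactly $u$ weights with $\eta(w)>0$, and
$$a_1\cdots a_u=\prod_{r\text{ above }\Lambda}\eta(r-q)\Big/\prod_{\eta(w)>0}\eta(w).$$
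\item If $p$ and $q$ are the first two fixed points on $\Lambda$, starting from either end, then $(p-q)/a_{u+1}$ is a weight at $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $X_\Lambda$ is connected, the multiset of the numbers $\eta(w)$ is the same at all its fixed points. Take $\xi$ generic and close to $\eta$. The fixed points on $\Lambda$ are $p_u,p_{u+1},\ldots$, and $p_j$ has $j$ weights that are positive for $\xi$. At the centre of the open cell of $X_\Lambda$, none of these is parallel to $\Lambda$. Hence $u$ weights are positive for $\eta$. Now let $\xi$ tend to $\eta$ in \eqref{eq:bezout}, for $j=u$ and for $j=u+1$.
\end{proof}

\subsection{Results from the literature}
We use the following two classification theorems. For the second, see also \cite{BKM}.

\begin{theorem}\label{thm:known}
Let $X$ be a Fano manifold of dimension $n$, with $\Pic X=\Z L$, $L$ ample, and index $k_0$.
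\begin{enumerate}
\item \textup{(Kobayashi--Ochiai \cite{KO})} If $k_0=n+1$, then $X\cong\PP^n$. If $k_0=n$, then $X\cong Q^n$.
\item \textup{(Mukai \cite{Mu}, Mella \cite{Me})} Let $n=5$ and $k_0=3$. If $L^5=16$, then $X$ is a hyperplane section of $LG(3,6)$. If $L^5=18$, then $X$ is the adjoint variety of $G_2$.
\end{enumerate}
\end{theorem}

We also need a well-known consequence of Grothendieck's purity theorem \cite[Exp.~X, Th\'eor\`eme~3.4]{SGA}. That theorem states that finite \'etale covers of the punctured spectrum of a local complete intersection ring of dimension at least three extend to \'etale covers of its spectrum.

\begin{lemma}\label{lem:purity}
Let $V$ be a local complete intersection variety that is smooth in codimension two. If $D$ is a Weil divisor on $V$ and $aD$ is Cartier for some $a\geq1$, then $D$ is Cartier.
\end{lemma}

\begin{proof}
The variety $V$ is normal, and we may assume that $aD$ is principal. The cyclic cover defined by $\bigoplus_{i=0}^{a-1}\OO_V(-iD)$ is normal and is \'etale over the smooth locus. By purity it is \'etale, so each summand is locally free.
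\end{proof}

\section{The Hilbert series and the sections of $L$}

\subsection{The convex set $K$}
Let $H_S(y,t)$ be the character of $S$, where $y$ records the degree and $t$ the weight. By the holomorphic Lefschetz formula \cite{AB},
$$H_S(y,t)=\sum_{p\in X^T}\frac{1}{(1-yt^p)\prod_{w\text{ at }p}(1-t^w)}.$$
Therefore $\Psi(y,t):=H_S(y,t)\prod_{p\in X^T}(1-yt^p)$ is a polynomial in $y$ with coefficients in $\Z[M]$. It satisfies $\Psi(0,t)=1$, $\Psi(1,1)=L^n$, and
\begin{equation}\label{eq:psi}
\Psi(t^{-p},t)=\frac{\prod_{q\neq p}(1-t^{q-p})}{\prod_{w\text{ at }p}(1-t^w)}\qquad\text{for every }p\in X^T.
\end{equation}
For circle actions, the right-hand sides go back to Petrie \cite{Pe} and Hattori \cite{Ha}.

\begin{definition}
Let $K\subset M_\R$ be the convex hull of the points $\beta/d$, for all monomials $y^dt^\beta$ of $\Psi$ with $d\geq1$. If $K\neq\varnothing$, we write $h_K(\xi)=\max_K\xi$.
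\end{definition}

\begin{proposition}\label{prop:flat}
If $K$ is contained in a line, then $X\cong\PP^n$, or $n$ is odd and $X\cong Q^n$.
\end{proposition}

\begin{proof}
Let $\lambda$ be a nonconstant rational affine function vanishing on $K$, and let $E$ be the set of fixed points at which $|\lambda|$ is largest. Take $p\in E$. By Lemma~\ref{lem:dim} we may rescale so that $\lambda(p)=1$. Let $\eta$ be the linear part of $\lambda$. As a power series in $y$, there is a unique expansion
$$\Psi=\prod_{d\geq1,\ \lambda(\beta/d)=0}(1-y^dt^\beta)^{\nu(d,\beta)},\qquad\nu(d,\beta)\in\Z.$$
The substitution $y=t^{-p}$ sends these monomials to distinct monomials $t^v$, where $v=\beta-dp$ and $\eta(v)=-d$.

By Lemma~\ref{lem:line}, all the vectors $q-p$ and $w$ in \eqref{eq:psi} have $\eta\leq0$. The factors with $\eta=0$ must cancel, because $\Psi(0,t)=1$. By uniqueness of product expansions, $\nu(d,\beta)$ is the number of fixed points equal to $p+v$, minus the multiplicity of $v$ as a weight at $p$. So almost all $\nu(d,\beta)$ vanish, and $\nu(d,\beta)\leq1$. If $\nu(d,\beta)=1$, then $p+v$ is a fixed point with $\lambda(p+v)=1-d$, and hence $d\leq2$.

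Let $\Psi_\kappa$ be the product of the factors with $\beta/d=\kappa$. Factors with different $\kappa$ are coprime, so each $\Psi_\kappa$ is a polynomial, and it does not vanish at $(1,1)$. Thus the exponents in $\Psi_\kappa$ add up to zero, and the nonzero exponent with the largest $d$, if there is one, is positive. Consequently, either $\Psi_\kappa=1$, or
$$\Psi_\kappa=\frac{1-y^2t^{2\kappa}}{1-yt^\kappa}=1+yt^\kappa\qquad\text{and}\qquad2\kappa-p\in E.$$
In the second case $E$ is symmetric about $\kappa$, as $p\in E$ was arbitrary. A finite set has at most one centre of symmetry, so $\Psi(y,1)$ is $1$ or $1+y$. Then $(X,L)$ has the Hilbert polynomial of $\PP^n$ or of $Q^n$, and hence the same index. We conclude by Theorem~\ref{thm:known}(1), since an even-dimensional quadric has Euler characteristic $n+2$.
\end{proof}

\subsection{Sections of degree one and their singular loci}
Let $\ell\geq2$ be the least integer with $a_\ell>1$, and put $\ell=n+1$ if there is none.

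\begin{definition}
A fixed point $p$ is \textbf{linear} if there is a section $s_p\in H^0(X,L)$ of weight $p$ with $s_p(p)\neq0$. In this case we fix such a section, and let $\Sigma_p$ be the locus where $s_p$ and $ds_p$ both vanish. A fixed point $q\neq p$ is a \textbf{neighbour} of $p$ if $q\notin\Sigma_p$.
\end{definition}

Lemma~\ref{lem:dim} gives the lower bound
\begin{equation}\label{eq:lower}
\codim\Sigma_p\geq1+\#\{\text{neighbours of }p\}.
\end{equation}
Upper bounds come from the following incidence count. For a set $B$ of linear points, let $\PP^B$ be the linear system spanned by the $s_r$ with $r\in B$. We identify its fixed point set with $B$.

\begin{lemma}\label{lem:incidence}
Let $\mathcal I\subset X\times\PP^B$ be a nonempty irreducible closed invariant set of pairs $(x,[s])$ with $s(x)=0$ and $ds(x)=0$. Let $J\subset B$ be the set of fixed points of its image in $\PP^B$. If $\dim\mathcal I\geq n-\gamma$, then
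$$\codim\Sigma_v\leq\gamma+|J|-1\qquad\text{for every }v\in J.$$
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:dim}, the image has dimension at most $|J|-1$. The fibre over $v$ is contained in $\Sigma_v$ and has dimension at least $\dim\mathcal I-|J|+1$.
\end{proof}

\begin{lemma}\label{lem:ci}
Let $\xi$ be generic and $1\leq j\leq\min(\ell,n)$, and suppose that $p_0,\ldots,p_{j-1}$ are linear. Put $S_j=S/(s_{p_0},\ldots,s_{p_{j-1}})$ and $V_j=\operatorname{Proj}S_j$.
\begin{enumerate}
\item The scheme $V_j$ is a complete intersection with cycle $a_jZ_j$, and $V_j\cap C_j^+$ has length $a_j$. The character of $S_j$ is $\Psi/\prod_{i\geq j}(1-yt^{p_i})$.
\item The points $p_0,\ldots,p_{j-1}$ are neighbours of one another.
\item If $j<\ell$, then $S_j$ is a domain, $p_j$ is a neighbour of each of $p_0,\ldots,p_{j-1}$, and $h_K(\xi)\leq\xi(p_j)$ provided $K\neq\varnothing$.
\end{enumerate}
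\end{lemma}

\begin{proof}
The zero set of these sections is $Z_j$, so they form a regular sequence in $S$. Since $a_1\cdots a_j=a_j$, this gives (1). They define a finite map $Y_{j-1}\to\PP^{j-1}$ of degree $a_1\cdots a_{j-1}=1$. It is an isomorphism, which gives (2).

If $j<\ell$, then $S_j$ is Cohen--Macaulay and generically reduced with irreducible spectrum, so it is a domain. As $V_j=Z_j$ is smooth at $p_j$, the differentials of the $j$ sections are independent there. Finally, all slopes occurring in $S_j$ have height at most $\xi(p_j)$, and by (1) the same is true for $\Psi$.
\end{proof}

\begin{lemma}\label{lem:independent}
In the situation of Lemma~\ref{lem:line}, suppose that $u<\ell$ and that the points $r$ above $\Lambda$ are linear. Then the $ds_r$ are independent at every fixed point $q\in\Lambda$. In particular, the weights at $q$ with $\eta(w)>0$ are the vectors $r-q$.
\end{lemma}

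\begin{proof}
Consider the fibre at $q$ of the Bia{\l}ynicki-Birula bundle over $X_\Lambda$ whose coordinates are the $u$ weights with $\eta(w)>0$. For any point of this fibre other than $q$, the orbit under the subtorus of $\eta$ has a limit in some $X_{\Lambda'}$ with $\Lambda'$ above $\Lambda$. The zero set of the $s_r$ does not meet $X_{\Lambda'}$, because it has no fixed point there. So on the fibre the $s_r$ vanish simultaneously only at $q$. By the weighted B\'ezout theorem and Lemma~\ref{lem:line}(1), they define a scheme of length $a_1\cdots a_u=1$.
\end{proof}

\begin{proposition}\label{prop:linear}
Suppose that $\dim K=2$. Then $\ell\leq n$. For every generic $\xi$, the points $p_0,\ldots,p_{\ell-1}$ are linear, and
$$\xi(p_\ell)<h_K(\xi)<\xi(p_{\ell-1}).$$
\end{proposition}

\begin{proof}
We show by induction on $j\leq\ell$ that the $j$ highest points are linear for every generic $\xi$. For $j=1$ this holds because $Z_1\in|L|$. Assume it for some $j<\ell$. By Lemma~\ref{lem:ci}(3), $h_K(\xi)\leq\xi(p_j)$ for every generic $\xi$. If $j=n$, this gives $h_K(\xi)+h_K(-\xi)<0$, which is absurd. So $j<n$, and the induction will also prove that $\ell\leq n$.

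Fix $\xi$, and suppose that $Z_j$ is not normal. It is Cohen--Macaulay and smooth on $C_j$, so it is singular along all of $Z_{j+1}$. At each point of $Z_{j+1}$, the differentials of $s_{p_0},\ldots,s_{p_{j-1}}$ are then dependent. So Lemma~\ref{lem:incidence} applies with $B=\{p_0,\ldots,p_{j-1}\}$ and $\gamma=j+1$. If $v=p_i$ is the highest point of $J$, then $|J|\leq j-i$, and
\begin{equation}\label{eq:cusp}
\codim\Sigma_v\leq2j-i.
\end{equation}

Let $I$ be the largest open arc of directions containing $\xi$ such that $v$ is among the $j$ highest points for each generic $\xi'\in I$. For such $\xi'$ we have $\xi'(v)>h_K(\xi')$. As $\dim K=2$, the arc $I$ is shorter than $\pi$, so $\xi$ is a positive combination of its endpoints $\xi^\pm$.

For a generic direction in $I$ close to $\xi^\pm$, let $B^\pm$ consist of the $j+1$ highest points with $v$ removed. By Lemma~\ref{lem:ci}, these are neighbours of $v$. Just beyond $\xi^\pm$ at least $j$ points are higher than $v$, so $\xi^\pm(q)\geq\xi^\pm(v)$ for all $q\in B^\pm$. Hence every point of $B^+\cap B^-$ is higher than $v$ for $\xi$, and $|B^+\cap B^-|\leq i$. So $v$ has at least $2j-i$ neighbours, and \eqref{eq:lower} contradicts \eqref{eq:cusp}.

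Thus $Z_j$ is normal. The generator of $L$ on $C_j$ has divisor $a_{j+1}Z_{j+1}$, so it is a regular section on $Z_j$. It lifts to $X$, because $S_j$ has depth at least two. Therefore $p_j$ is linear, and the induction is complete.

In $S_{\ell-1}$ all slopes have height at most $\xi(p_{\ell-1})$, with equality only for multiples of powers of $s_{p_{\ell-1}}$. So all slopes in $S_\ell$ are strictly lower, and Lemma~\ref{lem:ci}(1) gives $h_K(\xi)<\xi(p_{\ell-1})$.

On the other hand, $V_\ell\cap C_\ell^+$ has length $a_\ell>1$. So there is a function $f$ on $\{\sigma_{p_\ell}\neq0\}$, with a weight of positive height, that is nonzero on $V_\ell$. For large $k$, the section $f\sigma_{p_\ell}^k$ is nonzero in $S_\ell$ and its slope is higher than $p_\ell$. By Lemma~\ref{lem:ci}(1), $h_K(\xi)>\xi(p_\ell)$.
\end{proof}

\section{The supporting lines of $K$}\label{sec:lines}

In this section and the next we assume that $\dim K=2$, and we write $a=a_\ell\geq2$.

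\subsection{Outer points and their arcs}
A fixed point is \textbf{inner} if it lies in $K$, and \textbf{outer} otherwise. Orient the circle of directions. An outer point $x$ determines the open arc
$$I_x=\{\xi\mid\xi(x)>h_K(\xi)\},$$
which is shorter than $\pi$. By Proposition~\ref{prop:linear}, outer points are linear, and a generic $\xi$ lies in exactly $\ell$ arcs, namely those of the points of $R(\xi):=\{p_0,\ldots,p_{\ell-1}\}$.

If $\eta$ is an endpoint of one of these arcs, we call the supporting line $\Lambda=\{\eta=h_K(\eta)\}$ the \textbf{critical line} of $\eta$. It is rational. The outer points on one side of $K\cap\Lambda$ in $\Lambda$ have arcs ending at $\eta$, and those on the other side have arcs beginning at $\eta$. There is the same number $\tau\geq1$ of each kind, and $\ell-\tau$ fixed points lie above $\Lambda$.

The arcs of the points on one side are strictly nested. The shortest belongs to the point nearest to $K$, which we call \textbf{innermost}. For a generic $\xi$ just before $\eta$, the point $p_{\ell-1}$ is the innermost of those whose arcs end at $\eta$, and $p_\ell\in\Lambda$.

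Let $\NN_x$ be the set of outer points whose arcs meet $I_x$, including $x$ itself. Since all arcs are shorter than $\pi$,
\begin{equation}\label{eq:N}
|\NN_x|=\ell+\#\{\text{arcs beginning inside }I_x\}.
\end{equation}
By Lemma~\ref{lem:ci}(2), no point of $\NN_x$ lies in $\Sigma_x$. Hence
\begin{equation}\label{eq:basic}
\codim\Sigma_x\geq|\NN_x|.
\end{equation}

Given a nonempty set $J\subset R(\xi)$, consider the points of $J$ whose arcs begin first. Among them, let $v$ be the one whose arc ends last. We call $v$ the \textbf{leader} of $J$. At each direction as many arcs begin as end, so \eqref{eq:N} gives
\begin{equation}\label{eq:leader}
\begin{split}
|\NN_v|\geq\ell&+\#\{r\in R(\xi)\mid I_r\text{ begins later than }I_v\}\\
&+\#\{r\in R(\xi)\mid I_r\text{ ends earlier than }I_v\}.
\end{split}
\end{equation}
Every point of $J\setminus\{v\}$ is counted at least once on the right.

\subsection{Dimension estimates}

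\begin{lemma}\label{lem:spread}
Let $I_x$ end at $\eta$, let $\Lambda$ be the critical line of $\eta$, and let $\xi$ be generic and just before $\eta$. Suppose that $C_\ell\cap X_\Lambda\subset\Sigma_x$. Then there is a set $J$, consisting of $x$ and possibly some points above $\Lambda$, such that
$$\codim\Sigma_v\leq\ell+|J|-1\qquad\text{for every }v\in J.$$
\end{lemma}

\begin{proof}
Let $U$ be the set of fixed points above $\Lambda$. The conormal bundle of the cell $C_\ell$ has a frame $\theta_1,\ldots,\theta_\ell$ of weight vectors, whose weights $w_i$ are the weights at $p_\ell$ that are positive for $\xi$. By Lemma~\ref{lem:line}, $|U|$ of them have $\eta(w_i)>0$, and the others have $\eta(w_i)=0$. For $r\in R(\xi)$, trivialize $L$ and write $ds_r=\sum_ig_{ri}\theta_i$ on $C_\ell$. Here $g_{ri}$ is a polynomial of weight $r-p_\ell-w_i$ in coordinates whose weights satisfy $\eta\leq0$.

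Suppose that $\eta(w_i)=0$. For $r\in U$, the weight of $g_{ri}$ is positive for $\eta$, so $g_{ri}=0$. The polynomial $g_{xi}$ involves only the coordinates of $C_\ell\cap X_\Lambda$, so it vanishes by hypothesis. Thus $ds_x$ and the $ds_r$ with $r\in U$ lie in a subbundle of rank $|U|$.

By Lemma~\ref{lem:independent}, the $ds_r$ with $r\in U$ are independent at $p_\ell$, and hence on all of $C_\ell$. So at each point of $C_\ell$ exactly one section of the form $s_x+\sum_{r\in U}c_rs_r$ is singular, and at $p_\ell$ this section is $s_x$. Now apply Lemma~\ref{lem:incidence}, with $\gamma=\ell$, to the closure of the graph of this map.
\end{proof}

\begin{lemma}\label{lem:strict}
The inequality \eqref{eq:basic} is strict in each of the following cases:
\begin{enumerate}
\item[(a)] the critical line of some $\eta\in I_x$ contains an inner point;
\item[(b)] $x$ is not innermost on the critical line of one of the endpoints of $I_x$.
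\end{enumerate}
\end{lemma}

\begin{proof}
In case (a), the inner point is a further neighbour of $x$, by Lemma~\ref{lem:independent}.

In case (b), after reversing the orientation if necessary, we may assume that the endpoint is the end $\eta$ of $I_x$. Take $\Lambda$ and $\xi$ as in Lemma~\ref{lem:spread}, and let $E$ be the set of fixed points on $\Lambda$ that are not in $R(\xi)$. It is nonempty and disjoint from $\NN_x$.

Suppose that equality holds in \eqref{eq:basic}, and let $\Sigma$ be a component of $\Sigma_x$ of dimension $n-|\NN_x|$. By Lemma~\ref{lem:dim}, we have $\Sigma^T=X^T\setminus\NN_x$ and $\dim(\Sigma\cap X_\Lambda)=|E|-1$. As $\Sigma$ contains no point of $R(\xi)$, it lies in $Z_\ell$. But $Z_\ell\cap X_\Lambda$ is the union of $C_\ell\cap X_\Lambda$, which is a cell of dimension $|E|-1$, and of smaller cells. Therefore $C_\ell\cap X_\Lambda\subset\Sigma$.

Let $J$ be given by Lemma~\ref{lem:spread}, and let $v$ be its leader. The innermost point $p_{\ell-1}$ is not in $J$. Its arc begins later than $I_x$, and so later than $I_v$. By \eqref{eq:basic} and \eqref{eq:leader}, $\codim\Sigma_v\geq\ell+|J|$, which contradicts Lemma~\ref{lem:spread}.
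\end{proof}

\subsection{The cyclic order}

\begin{proposition}\label{prop:two}
Every critical line contains exactly two fixed points.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the critical line of $\eta$, let $\xi$ be generic and just before $\eta$, and put $x=p_{\ell-1}$. On the reduced complete intersection $Z_{\ell-1}$, the divisor of $s_x$ is $aZ_\ell$. This variety contains the curve $Z_{n-1}$, which is the curve $Y_1$ for $-\xi$ and so has degree $a_1=1$. Since $a\geq2$, the divisor $Z_\ell$ is not Cartier.

By Lemma~\ref{lem:purity}, the singular locus of $Z_{\ell-1}$ is nonempty, of dimension at least $n-\ell-1$. Lemma~\ref{lem:incidence} then gives a nonempty set $J\subset R(\xi)\setminus\{x\}$ whose leader $v$ satisfies
\begin{equation}\label{eq:upper}
\codim\Sigma_v\leq\ell+|J|.
\end{equation}

Suppose that $v\in\Lambda$. Then $v$ is not innermost and $I_x$ begins later than $I_v$. So \eqref{eq:leader} gives $|\NN_v|\geq\ell+|J|$, and Lemma~\ref{lem:strict}(b) contradicts \eqref{eq:upper}.

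Hence $v$ is above $\Lambda$, and $I_x$ ends earlier than $I_v$. Again $|\NN_v|\geq\ell+|J|$, so
$$\codim\Sigma_v=|\NN_v|=\ell+|J|.$$
By Lemma~\ref{lem:strict}(a), $\Lambda$ contains no inner point. By Lemma~\ref{lem:strict}(b), $v$ is innermost at the beginning of its arc. As $v$ is the leader, all other points of $J$ then have arcs that begin later. The $\tau$ arcs ending at $\eta$ end earlier than $I_v$, so \eqref{eq:leader} gives $|\NN_v|\geq\ell+|J|-1+\tau$. Thus $\tau=1$.
\end{proof}

Let $N$ be the number of outer points. Their arcs begin at distinct directions, and we label the points $A_i$, for $i\in\Z/N$, in the cyclic order of these directions. The lengths of the arcs add up to $2\pi\ell$, so $N>2\ell$.

\begin{proposition}\label{prop:cyclic}
The arc of $A_i$ ends where the arc of $A_{i+\ell}$ begins. Thus the critical lines are the lines $A_iA_{i+\ell}$, and the fixed points above such a line are $A_{i+1},\ldots,A_{i+\ell-1}$. Moreover, no inner point is a neighbour of an outer point.
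\end{proposition}

\begin{proof}
Let $x$ be outer, and let $q$ be the other fixed point on the critical line $\Lambda$ at the end of $I_x$. By Lemma~\ref{lem:line}(2), the only weight at $q$ parallel to $\Lambda$ is $(x-q)/a$. As $ds_x(q)$ has weight $x-q$, it vanishes. Since $C_\ell\cap X_\Lambda=\{q\}$, Lemma~\ref{lem:spread} gives $\codim\Sigma_x\leq2\ell-1$.

By \eqref{eq:N} and \eqref{eq:basic}, at most $\ell-1$ arcs begin inside each arc. On the other hand, each arc begins inside exactly $\ell-1$ arcs. So exactly $\ell-1$ arcs begin inside each arc, which gives the first two claims. Now $|\NN_x|=2\ell-1$, and by \eqref{eq:lower} the point $x$ has no neighbours outside $\NN_x$.
\end{proof}

\section{A recurrence for the outer points}

Put $b=a_{\ell+1}$ and $s_i=s_{A_i}$, and consider the varieties
$$F_i=Z(A_i,\ldots,A_{i+\ell-1})\qquad\text{and}\qquad W_i=Z(A_i,\ldots,A_{i+\ell}).$$
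We have $F_i=Z_\ell$ for all generic $\xi$ between the beginnings of the arcs of $A_{i+\ell-1}$ and $A_{i+\ell}$. Near the first of these directions $p_\ell=A_{i-1}$, and near the second $p_\ell=A_{i+\ell}$. So $W_{i-1}$ and $W_i$ are distinct prime divisors of $F_i$, with the same class in $X$, and the complement of each is a cell. In particular, $F_i$ is smooth in codimension one. On $F_i$, the sections $s_{i-1}$ and $s_{i+\ell}$ have divisors $bW_{i-1}$ and $bW_i$.

The twisted form
$$\omega_i=ds_{i+1}\wedge\cdots\wedge ds_{i+\ell-1}$$
is a well-defined section of $\Omega_X^{\ell-1}\otimes L^{\ell-1}$ on $F_i\cup F_{i+1}$. By Lemma~\ref{lem:independent}, it is nonzero at $A_i$ and $A_{i+\ell}$. Hence it vanishes nowhere on the cells $F_i\setminus W_i$ and $F_{i+1}\setminus W_i$. Let $m_i$ be the order of vanishing of $\omega_i|_{F_i}$ along $W_i$.

\begin{lemma}\label{lem:recurrence}
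The order of vanishing of $\omega_{i-1}|_{F_i}$ along $W_{i-1}$ is also $m_i$. Moreover, $m_i\geq1$ and
\begin{equation}\label{eq:recurrence}
b\,(A_{i+\ell-1}-A_i)=m_i\,(A_{i+\ell}-A_{i-1}).
\end{equation}
\end{lemma}

\begin{proof}
The sections $s_i,\ldots,s_{i+\ell-1}$ cut out $F_i$ with multiplicity $a\geq2$, so their differentials are dependent along $F_i$. Hence $\omega_i=\varphi\,\omega_{i-1}$ on $F_i$, for a rational function $\varphi$ of weight $A_{i+\ell-1}-A_i$. Its divisor is $m_iW_i-m'W_{i-1}$, where $m'$ is the order in the statement. Taking degrees gives $m'=m_i$. The function $\varphi^b(s_{i-1}/s_{i+\ell})^{m_i}$ has zero divisor, so it is constant, and its weight is zero. This is \eqref{eq:recurrence}. The left-hand side is nonzero, so $m_i\neq0$.
\end{proof}

\begin{lemma}\label{lem:inequality}
For every $i$ we have $b\geq(a-1)m_i$.
\end{lemma}

\begin{proof}
Take $i=0$. Let $A_0A_\ell$ be the critical line of $\eta$, and put $w=(A_\ell-A_0)/a$. In \eqref{eq:psi} for $p=A_0$, the factors that are positive for $\eta$ cancel, by Lemma~\ref{lem:independent}. So the terms of $\Psi(t^{-A_0},t)$ on which $\eta$ vanishes add up to
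$$\frac{1-t^{aw}}{1-t^w}=1+t^w+\cdots+t^{(a-1)w}.$$
Hence $\Psi$ contains a monomial $y^dt^{dA_0+w}$ with $d\geq1$, and $A_0+w/d\in K$.

By \eqref{eq:recurrence}, the segment $A_0A_\ell$ meets the supporting line $A_{-1}A_{\ell-1}$ at the point
$$\frac{bA_0+m_0A_\ell}{b+m_0}=\frac{bA_{\ell-1}+m_0A_{-1}}{b+m_0}.$$
The point $A_0$ is above this line, and $A_0+w/d$ is not. Therefore $m_0/(b+m_0)\leq1/(ad)\leq1/a$.
\end{proof}

\begin{lemma}\label{lem:constant}
The integer $m_i$ does not depend on $i$.
\end{lemma}

\begin{proof}
As the indices are cyclic, it is enough to prove that $m_1\geq m_0$. We work in the local ring $\OO$ of $X$ at the generic point of $W_0$, and trivialize $L$. This ring is regular of dimension $\ell+1$, and $F_0$ and $F_1$ are regular curves in its spectrum.

Since $\omega_{-1}$ is nonzero at this point, $\OO/(s_0,\ldots,s_{\ell-2})$ is regular of dimension two. In it, $s_{\ell-1}$ has divisor $aF_0$. So the ideal of $F_0$ has the form $\mathfrak p=(s_0,\ldots,s_{\ell-2},z)$, and
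\begin{equation}\label{eq:local}
s_{\ell-1}=\varepsilon z^a+q_0s_0+\cdots+q_{\ell-2}s_{\ell-2},
\end{equation}
where $\varepsilon$ is a unit and $q_r\in\OO$. On $F_0$ this gives $\omega_0=\pm q_0\,\omega_{-1}$. Let $\mathfrak m$ be the maximal ideal of $\OO$. By the definition of $m_0$, the element $q_0$ and all the coefficients of $\omega_0$ lie in $\mathfrak m^{m_0}+\mathfrak p$.

Let $\nu$ be the order of vanishing on $F_1$. There $s_1,\ldots,s_{\ell-1}$ vanish identically and $\nu(s_0)=b$. So the least value of $\nu$ on $\mathfrak p$ is $\gamma=\min(b,\nu(z))$, and \eqref{eq:local} gives $a\,\nu(z)=b+\nu(q_0)$.

Suppose that $\gamma<m_0$. Then $\gamma=\nu(z)$, because $b\geq m_0$, and $\nu(q_0)\geq\gamma$. Thus $(a-1)\gamma\geq b$, contrary to Lemma~\ref{lem:inequality}. So $\gamma\geq m_0$, and $\omega_0$ vanishes to order at least $m_0$ on $F_1$. By Lemma~\ref{lem:recurrence}, this order is $m_1$.
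\end{proof}

\begin{proposition}\label{prop:hexagon}
If $\dim K=2$, then $\ell=2$ and $N=6$. Moreover $a\in\{2,3\}$, the integer $b$ is even, and, for a suitable choice of origin in $M_\R$,
$$A_{i-1}+A_{i+1}=A_i\qquad\text{for all }i.$$
\end{proposition}

\begin{proof}
Write $m=m_i$ and $\rho=b/m$, so that $\rho\geq a-1\geq1$. If $\rho=1$, then by \eqref{eq:recurrence} all the segments $A_iA_{i+\ell}$ have the same midpoint. The half-planes below the critical lines then meet only in this point, since consecutive normal directions differ by less than $\pi$. This contradicts $\dim K=2$. So $\rho>1$.

Let $\zeta=e^{2\pi\sqrt{-1}/N}$. We claim that $\sum_i\zeta^{-i}A_i\neq0$; the argument is the classical one of Sturm and Hurwitz. The vectors $A_{i+\ell}-A_i$ direct the successive critical lines, so they turn once around the circle, in steps smaller than $\pi$. Their values $\delta_i$ under a generic linear form are nonzero, add up to zero, and change sign exactly twice around $\Z/N$. Choose $\alpha,\theta\in\R$ such that $\alpha+\cos(2\pi i/N-\theta)$ has the sign of $\delta_i$ for all $i$. Then $\sum_i\delta_i\cos(2\pi i/N-\theta)>0$, and the claim follows.

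Multiplying \eqref{eq:recurrence} by $\zeta^{-i}$ and summing over $i$, we obtain
\begin{equation}\label{eq:zeta}
1-\zeta^{\ell+1}=\rho\,\zeta\,(1-\zeta^{\ell-1}).
\end{equation}
Let $k\geq2$ be the numerator of $\rho$ in lowest terms. Then $(1-\zeta^{\ell+1})/k$ is an algebraic integer, and it is nonzero because $\ell+1<N$. All its conjugates have absolute value at most $2/k$. Its norm is at least one in absolute value, so $k=2$ and $\zeta^{\ell+1}=-1$.

Hence $\rho=2$ and $N=2\ell+2$, and \eqref{eq:zeta} becomes $\zeta+\zeta^{-1}=1$. So $N=6$ and $\ell=2$. Also $b=2m$, and $a\leq3$ by Lemma~\ref{lem:inequality}. Finally, \eqref{eq:recurrence} now says that $A_{i-1}-A_i+A_{i+1}$ does not depend on $i$. We take this point as the origin.
\end{proof}

\section{Examples}\label{sec:examples}

We check that all the varieties in Table~\ref{table:intro} occur.

\subsection{The homogeneous examples}
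For $n\geq2$, a maximal torus of $PGL_{n+1}$ acts on $\PP^n$ with $n+1$ fixed points. For odd $n\geq3$, so does a maximal torus of $SO_{n+2}$ on $Q^n$. The fivefold $X_{18}$ is the closed orbit of $G_2$ in $\PP(\mathfrak g_2)$. The fixed points of a maximal torus on it correspond to the six long roots.

\subsection{The fivefold $X_{16}$}
All smooth hyperplane sections of $LG(3,6)$ are equivalent under $Sp_6$ (see \cite{IR}). Take a symplectic basis $e_1,e_2,e_3,f_1,f_2,f_3$ of $\C^6$, and let
$$T=\{\operatorname{diag}(t_1,t_2,t_3,t_1^{-1},t_2^{-1},t_3^{-1})\mid t_1t_2t_3=1\}.$$
This torus acts faithfully on $LG(3,6)$, and its fixed points are the eight coordinate Lagrangian subspaces.

Consider the invariant hyperplane section on which the Pl\"ucker coordinates of $e_1\wedge e_2\wedge e_3$ and $f_1\wedge f_2\wedge f_3$ are equal. It contains exactly six of the fixed points. At each of them, one of these two coordinates vanishes to order one and the other to order two. So the section is smooth at its fixed points, and hence everywhere. The weights at these points generate the character lattice, so the action on the section is faithful.

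\section{Proof of Main Theorem}

\begin{proof}[Proof of Main Theorem]
A general two-dimensional subtorus has the same fixed points, so we may assume that the torus has dimension two. By Proposition~\ref{prop:flat}, we may also assume that $\dim K=2$. By Proposition~\ref{prop:hexagon}, the outer points then form an affinely regular hexagon centred at the origin.

We first locate the inner points. For any generic $\xi$, the point $p_2$ is outer. Otherwise, by Proposition~\ref{prop:cyclic}, both $s_{p_0}$ and $s_{p_1}$ would vanish to order at least two at $p_2$. They would then cut out a scheme of length at least four on $C_2^+$, whereas this length is $a\leq3$ by Lemma~\ref{lem:ci}(1). Taking $\xi$ close to the outer normal of a side of the hexagon, we see that no inner point is higher than the origin in the direction of that normal. As this holds for all six sides, the origin is the only possible inner point. Thus $n=5$ or $n=6$.

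Now apply Lemma~\ref{lem:line}(2) to the lines $\Lambda$ spanned by the fixed points.
\begin{itemize}
\item For each of the six sides, $X_\Lambda$ is a rational curve of degree $a_1=1$.
\item For each of the six short diagonals, $X_\Lambda$ is a rational curve of degree $a_2=a$.
\item For each of the three long diagonals, $X_\Lambda$ is $\PP^1$ if $n=5$. If $n=6$, it is a smooth rational surface with $b_2=1$, that is, $\PP^2$. In both cases $L$ restricts to $\OO(b)$.
\end{itemize}

\emph{Suppose that $n=6$.} In each of the three planes take the three coordinate lines. With the twelve other curves, we obtain $21$ smooth invariant curves whose tangent lines give a weight decomposition of the tangent space at every fixed point. By localization, the sum of their anticanonical degrees is $c_1c_5[X]$ (see Godinho--Sabatini \cite[Proposition~4.6]{GS}). By Libgober--Wood \cite{LW}, the Chern number $c_1c_{n-1}$ is determined by the Hodge numbers, so it takes the same value as on $\PP^6$. Therefore
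$$k_0\,(6+6a+9b)=147.$$
This is impossible, because $b$ is even.

\emph{Hence $n=5$.} The weights at $A_i$ are
$$A_{i\pm1}-A_i,\qquad\frac{A_{i\pm2}-A_i}{a},\qquad\frac{A_{i+3}-A_i}{b},$$
and their sum is $-(1+3/a+2/b)A_i$. This sum is the weight of the canonical bundle at $A_i$, which equals $-k_0A_i$ up to a constant independent of $i$. So
$$k_0=1+\frac3a+\frac2b.$$
Since $k_0$ is an integer, $a\in\{2,3\}$ and $b$ is even, the pair $(a,b)$ is $(2,4)$ or $(3,2)$. In both cases $k_0=3$. Formula \eqref{eq:bezout} with $j=5$ gives $L^5=a^2b$, which is $16$ or $18$. The result follows from Theorem~\ref{thm:known}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kahler}]
A generic component of the moment map is a perfect Morse function, so $b_2(X)=1$. Hence $X$ is projective, by the Kodaira embedding theorem. The action extends to a faithful algebraic action of the complexified torus with the same fixed points, and Main Theorem applies. In each dimension the varieties in Table~\ref{table:intro} have different degrees $L^n$, and so different integral cohomology rings.
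\end{proof}

\end{document}
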